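\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\Real}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}

\begin{document}

\title[Convergence of Fukaya categories]{Generalized neck analysis and the convergence of weakly exact Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fukaya category of finitely many weakly exact Lagrangians in a closed symplectic manifold has a model whose structure constants are convergent series. The main step is a bound, exponential in the area, for an averaged count of holomorphic polygons. It rests on an estimate for generalized neck domains that is linear in the energy.
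\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a closed connected symplectic manifold. We consider closed, connected, oriented, spin Lagrangian submanifolds $L_0,\dots,L_m$ such that

(L1) each $L_i$ is weakly exact, that is, $\omega$ vanishes on $\pi_2(X,L_i)$;

(L2) they are pairwise transverse and no three have a common point.

Put $L=\bigcup L_i$ and $\Gamma=H_2(X,L;\mathbb Z)$, and fix a norm on $\Gamma\otimes\Real$. The Novikov ring consists of the real formal sums $\sum_{\beta\in\Gamma}a_\beta T^\beta$ with finitely many terms below each level of $\omega$. In the directed Fukaya category, $\hom(L_i,L_j)$ for $i<j$ is the free $\mathbb Z/2$-graded module on $L_i\cap L_j$ over this ring. The operations are
\begin{equation}\label{eqn:mu}
\mu^k(x_k,\dots,x_1)=\sum_{x_0,\beta}n(\mathbf x,\beta)\,T^\beta x_0,\qquad \mathbf x=(x_0,\dots,x_k),
\end{equation}
where $n(\mathbf x,\beta)$ is the signed number of rigid $J$-holomorphic polygons with corners $\mathbf x$ and class $\beta$ (see \cite{Au,S}).

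In Kontsevich's formulation of mirror symmetry \cite{K}, the weight $T^\beta$ is the number $e^{-\omega(\beta)}$. This raises the question whether the series converge, at least after $\omega$ is multiplied by a large constant. Gromov compactness makes each coefficient finite but says nothing about its size, and the question is usually avoided by working over a Novikov field, as in \cite{KS}.

Convergence is known in examples where the category can be computed. For affine Lagrangians in tori the series are theta functions and their generalizations \cite{PZ,F1}. The general results that we know of have a different nature. Fukaya \cite{F2} proved convergence in the $T$-adic topology, for which the boundary of a curve matters (see also \cite{GS}) but the number of curves does not. Groman \cite{G} obtained a quantitative thick-thin decomposition of a single curve. For closed curves, exponential bounds are conjectured in \cite{Z}; see \cite{Mc} for a factorial bound for projective varieties and \cite{I} for convergence by localization. Those are statements about invariants. The numbers in \eqref{eqn:mu} depend on $J$, and only the isomorphism class of $\mu$ is invariant. One therefore has to find a good representative of that class.

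Our main theorem provides one.

\begin{thm}\label{thm:main}
Assume (L1) and (L2). There are real numbers $\tilde n(\mathbf x,\beta)$ and a constant $C$ with the following properties.

(1) Used in \eqref{eqn:mu}, they define an $A_\infty$ structure $\tilde\mu$. There is an $A_\infty$ isomorphism from $\mu$ to $\tilde\mu$ that is the identity up to terms of positive area.

(2) If $\tilde n(\mathbf x,\beta)\ne0$, then $1+\abs\beta\le C\omega(\beta)$. For every $E>0$,
\[
\sum_{\mathbf x}\ \sum_{\omega(\beta)\le E}\abs{\tilde n(\mathbf x,\beta)}\le e^{CE}.
\]
\end{thm}

\begin{rem}
Let $\chi:\Gamma\to\mathbb C^*$ be a character such that $\log\abs\chi$ is within $cR$ of $-R[\omega]$, with $c$ small and $R$ large. By (2), the substitution $T^\beta\mapsto\chi(\beta)$ gives absolutely convergent series. So $\tilde\mu$ is a holomorphic family of $A_\infty$ categories over $\mathbb C$, parametrized by complexified symplectic classes and holonomies near the large volume limit.
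\end{rem}

The proof takes its starting point from Yin's analysis of harmonic maps \cite{Y}. There, ghost bubbles and necks are treated together as one multiply connected {\it generalized neck domain}, on which a conformal metric gives every connector bounded geometry. The domain carries a weight with one decaying term for each real bubble, and this weight is exponential in the distance to the real bubbles. Estimates are proved by comparing a connector with the next layer of pieces and iterating.

Under (L1) no sphere or disc bubbles off. Still, a polygon of area $E$ may vary on about $E$ different scales, and it has generalized neck domains of unbounded complexity as $E\to\infty$. We attach a random perturbation of the equation to each place where the map really varies, and spread it over the generalized neck domain with a weight of Yin's type. A piece at depth $j$ then receives a perturbation of size about $8^{-j}$, which costs a factor $e^{Cj}$ in the expected number of solutions. A layer by layer comparison shows that the sum of all depths is $O(E)$. Finally, the two halves of a broken polygon are perturbed independently. For this reason the {\it expected} counts define an $A_\infty$ structure isomorphic to $\mu$.

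Several other ingredients are borrowed. Averaging over families of perturbations and the integration of pseudo-isotopies are taken from \cite{F2}. Estimating an expected number of zeros by an integral of a Jacobian is the method of Kac and Rice. The gluing argument follows the scheme of \cite[Sections 18--19]{KM}.

As an application, we remove (L2) and the ordering of the objects. Let $\Lambda$ be the field of series $\sum a_iT^{\lambda_i}$ with $a_i\in\mathbb C$ and real $\lambda_i\to\infty$. Let $F\subset\Lambda$ consist of the series that converge absolutely for all small $T>0$.

\begin{thm}\label{thm:app}
Let $Y_0,\dots,Y_{n-1}$ be closed, connected, oriented, spin, weakly exact Lagrangians in $X$. The full subcategory of the Fukaya category over $\Lambda$ with these objects has a minimal model whose structure constants all lie in $F$.
\end{thm}

\begin{rem}
In Theorem \ref{thm:app} the radius of convergence may depend on the number of inputs. We make no claim about the integers $n(\mathbf x,\beta)$ for a given $J$, or about Lagrangians that bound discs of positive area.
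\end{rem}

Section \ref{sec:gneck} introduces the perturbed equation and its generalized neck domain. Section \ref{sec:est} contains the estimates that are uniform in the area. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and Theorem \ref{thm:app} in Section \ref{sec:app}. The appendix treats gluing.

\section{The generalized neck domain of a polygon}\label{sec:gneck}

We use parameters $\varepsilon_0,r_0,b,\theta,\delta,K$, a finite dimensional space $\mathcal E$, and parameters $\kappa,\varepsilon$. They are chosen in this order. The number $K$ is large and the others are small. Constants $c,C$ may depend on parameters already chosen, but never on the map or its area. We write $\varepsilon'$ for any quantity that tends to zero with $\varepsilon$ when the other parameters are fixed. We embed $X$ in some $\Real^q$ and write $E(D)=\int_D\abs{du}^2$.

\subsection{Polygons as slit strips}

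Let $0\le i_0<\dots<i_k\le m$, $k\geq1$, and $\tau=(\tau_{i_1},\dots,\tau_{i_{k-1}})\in\Real^{k-1}$. Cut $\Real\times[i_0,i_k]$ along the rays $[\tau_i,\infty)\times\set i$ and complete it in the path metric. We call the result $S=S_\tau$ and use the coordinate $z=s+\sqrt{-1}y$. Distances and balls refer to the path metric. At a {\bf tip} $z_i=\tau_i+\sqrt{-1}\,i$, the conformal coordinate is $\sqrt{z-z_i}$.

The surface $S$ is a disc with one boundary puncture on the left and $k$ on the right. By the Schwarz--Christoffel formula, every such disc arises from a $\tau$ that is unique up to translation (compare \cite{Ek}). Gluing is concatenation of strips.

Our maps $u:S\to X$ are locally $W^{1,4}$ in conformal coordinates. They send the boundary at height $i$ to $L_i$, and converge to $x_0,\dots,x_k$ at the ends, in $W^{1,4}$ on pieces of unit length. We use compatible almost complex structures $J=(J_y)_{y\in[0,m]}$ that depend only on the height.

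A generic such $J$ is regular for all polygons. For $k=1$ this is \cite{FHS}. For $k\ge2$ the same argument applies once we have a point at which $s\mapsto u(s,y)$ is an immersion and takes a value that it takes nowhere else, limits included. Choose $y\notin\mathbb Z$ such that this curve misses $x_0$. It ends at some $x_j\ne x_0$ by (L2), so the asymptotic formula of \cite{RS} shows that every $s\ll0$ will do. We fix a regular $J$ and use it to define \eqref{eqn:mu}.

\subsection{The perturbation}

Fix $\varphi\in C_c^\infty((0,1)^2)$ with $\varphi\ge0$ and $\int\varphi=1$. Fix a smooth $\vartheta:\Real\to[0,1]$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. For a dyadic interval $H=(y_H,y_H+r)\subset[i_0,i_k]$ with $r\le1$ and for $1\le a\le q$, put
\[
h_{H,a}(s)=\int\varphi(s',y')\,u^a(s+rs',y_H+ry')\,ds'dy'.
\]

\begin{defn}
A {\bf marker} of $u$ is a triple $p=(H,a,s_p)$ such that
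\[
h_{H,a}(s_p)\in\delta\mathbb Z\qquad\text{and}\qquad\Delta_p:=\delta^{-1}r\abs{h'_{H,a}(s_p)}\ge1/2 .
\]
Its size is $r_p=r$ and its square is $Q_p=(s_p,s_p+r)\times H$.
\end{defn}

For $j\ge1$ we have $r^j|h^{(j)}_{H,a}|\le C_j\osc u$, with the oscillation taken over the corresponding square. So there are finitely many markers, and two with the same $(H,a)$ are at least $cr$ apart.

A {\bf term} is a pair $\alpha=(p,Q)$, where $p$ is a marker and
\[
Q=(s_p+n\ell,\,s_p+(n+1)\ell)\times H'.
\]
Here $H'\subset[i_0,i_k]$ is a dyadic interval of length $\ell\in[r_p,1]$ with $\dist(H,H')\le K\ell$, and $n$ is an integer with $\abs n\le K$. The amplitude of $\alpha$ is
\begin{equation}\label{eqn:amp}
a_\alpha=\Big(\frac{r_p}{\ell}\Big)^3\vartheta(\Delta_p)\prod_i\vartheta\Big(\frac{\tau_i-s_p}{\ell}+K+2\Big),
\end{equation}
where $i$ runs over the heights of the slits between $H$ and $H'$. We record two properties of this product.

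(A1) If it is nonzero, then $Q$ is within $C\ell$ of $Q_p$, and each tip $z_i$ involved is within $C\ell+\abs{\tau_i-s_p}$ of $Q_p$. Indeed, one can pass all these slits at $s=s_p-(K+1)\ell$.

(A2) Suppose that a square $Q$ of the above grid, with $r_p\le\ell\le1$, is within $(K-2)\ell$ of $Q_p$. Then $(p,Q)$ is a term, and every argument in the product is at least $4$.

Let $\mathcal E$ be an even dimensional space of smooth $\Real^q$-valued one-forms with compact support in $(0,1)^2$. For $\xi\in\mathcal E$, let $e_Q[\xi]$ be its pullback by the translation and dilation that take $Q$ to $(0,1)^2$. Given $\xi_\alpha\in\mathcal E$ with $\abs{\xi_\alpha}\le\varepsilon$ for every term, and given $t\in[0,1]$, our equation is
\begin{equation}\label{eqn:main}
(du-\Pi_u\Theta)^{0,1}_J=0,\qquad\Theta=t\sum_{\alpha=(p,Q)}a_\alpha\,e_Q[\xi_\alpha].
\end{equation}
Here $\Pi_u$ is the orthogonal projection to $T_uX$. The equation is invariant under translation in $s$. By a {\bf solution} we mean a pair $(\tau,u)$, with $u$ nonconstant, that satisfies it for some $t$ and $\xi$. Since $\Theta$ is smooth with compact support, solutions are smooth and have finite energy.

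\begin{lem}\label{lem:size}
(1) For every $z$ and $\ell$, the sum of $(r_p/\ell)^3$ over the terms whose square has side $\ell$ and contains $z$ is at most $C$.

(2) At most $CE(D)$ markers have their square in a given set $D$.

(3) We have $\int_S\abs\Theta^2\le\varepsilon'E(S)$. If $D$ is a ball of radius at most $1$, then $\int_D\abs\Theta^2\le\varepsilon'(1+E(2D))$.
\end{lem}

\begin{proof}
At most $C(\ell/r)^2$ markers of size $r$ contribute to (1), and $\sum_{r\le\ell}r/\ell\le2$.

For (2), work in each strip $\Real\times(i-1,i)$. If $Q_p\subset D$, the maximal function of $1_D\abs{du}$ is at least $c/r_p$ on $Q_p$. Squares of equal size have bounded overlap. So $\sum r_p^{-2}1_{Q_p}$ is at most $C$ times the square of this maximal function, and we integrate.

For (3), take any set of $n$ markers, and consider their terms with $\ell=2^jr_p$ for a fixed $j$. At most $C4^j$ of these squares of a given side contain a given point. Hence their contribution to $\abs\Theta$ is at most $C\varepsilon2^{-j}\max_Q\ell^{-1}1_Q$, whose $L^2$ norm is at most $C\varepsilon2^{-j}\sqrt n$. Summing over $j$ and using (2) gives the first bound.

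For the second bound, apply this to the markers with $Q_p\subset2D$. If $D$ has radius $\lambda$, every other term that contributes on $D$ has $\ell\ge c\lambda$ by (A1). By (1), these add up to at most $C\varepsilon/\lambda$.
\end{proof}

Since $J$ is compatible with $\omega$, a solution satisfies
\begin{equation}\label{eqn:energy}
E(D)\le C\int_Du^*\omega+C\int_D\abs\Theta^2 .
\end{equation}
In particular $E(S)\le C\omega(\beta)$. Classes in $H^2(X,L;\Real)$ are represented by closed forms supported in $X\setminus L$, so we also have $\abs\beta\le CE(S)$.

\subsection{Cells and centers}

Let $r_0<1/100$ be a small power of $2$. For a solution $u$, let $\rho(z)$ be the largest $r\le r_0$ such that
\begin{equation}\label{eqn:rho}
\abs{u(w)-u(w')}\le\varepsilon_0\big(\dist(w,w')/r\big)^{1/8}\qquad\text{for all }w,w'\in B(z,r).
\end{equation}
This function is positive and $1$-Lipschitz, and it equals $r_0$ far out on the ends.

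Cover $S$ by {\bf cells} $B=B(z,r_B)$ with $c\rho(z)\le r_B\le\rho(z)/10$. We require the balls $2B$ to have bounded overlap. Each of them is to be an interior disc, a half disc centered on the boundary and containing no tip, or a slit disc centered at a tip. We identify $2B$ with a fixed disc or half disc by rescaling, after taking a square root in the last case. Norms on cells are taken in these coordinates. They play the role of the metric $\bar g_i$ in \cite{Y}.

By \eqref{eqn:rho}, $\rho\le Cr_p$ on the square of any marker. By (A1), $\rho\le C\ell$ on $Q$ whenever $a_\alpha\ne0$. A form $e_Q[\xi]$ then has size $C\abs\xi\rho/\ell$ on each cell that meets it. Lemma \ref{lem:size}(1) therefore gives $\norm\Theta_{C^3(2B)}\le\varepsilon'$.

We choose $\varepsilon_0$ and $r_0$ so small that \eqref{eqn:main} is a small perturbation of a constant coefficient boundary value problem whenever $\osc_{2B}u\le3\varepsilon_0$. Elliptic estimates \cite[Appendix B]{MS} give
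\begin{equation}\label{eqn:elliptic}
\norm{du}_{C^2(B)}\le C\big(\osc_{2B}u+\norm\Theta_{C^3(2B)}\big)\le C,
\end{equation}
with $C$ independent of the parameters from $b$ on.

\begin{defn}
A point $w$ is a {\bf center} if $\osc_{B(w,\rho(w)/2)}u\ge b$. The {\bf generalized neck domain} of $u$ is the complement of the set of centers.
\end{defn}

Centers take the place of the real bubbles of \cite{Y}.

\begin{lem}\label{lem:center}
(1) If $\rho(z)<r_0$, then there is a center within $3\rho(z)$ of $z$. Moreover $E(B(z,5\rho(z)))\ge c_0$, where $c_0>0$ does not depend on $b$.

(2) For every center $w$, there is a marker $p$ with $\Delta_p\ge3$, $Q_p\subset B(w,\rho(w))$ and $\theta\rho(w)/2\le r_p\le\theta\rho(w)$.
\end{lem}

\begin{proof}
(1) This is the usual point selection argument. Let $w_1$ minimize $\rho+\frac12\dist(z,\cdot)$, and put $\rho_1=\rho(w_1)$. Then $\rho_1\le\rho(z)$ and $\dist(z,w_1)\le2\rho(z)$. On $\bar B(w_1,\rho_1)$ we have $\rho_1/2\le\rho\le2\rho_1$.

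Since $\rho_1<r_0$ and $u$ is $\frac12$-H\"older, two distinct points $w,w'$ of this closed ball give equality in \eqref{eqn:rho}. By \eqref{eqn:elliptic}, $\abs{u(w)-u(w')}\le C(\dist(w,w')/\rho_1)^{1/2}$. Hence $\dist(w,w')\ge c\rho_1$ and $\abs{u(w)-u(w')}\ge c$.

Join $w$ to $w'$ through $w_1$. At some point $w_2$ of this path, the oscillation on $B(w_2,\rho_1/4)$ is at least a constant $b_0$. We require $b\le b_0$, so that $w_2$ is a center. The energy bound follows from \eqref{eqn:elliptic}.

(2) By \eqref{eqn:elliptic}, $B(w,\rho(w))$ contains a disc of radius $c\rho(w)$, disjoint from the lines $y\in\mathbb Z$, on which $du$ is almost constant and $\rho(w)\abs{du}\ge c$. By the equation, $\rho(w)\abs{\partial_su^a}\ge c$ there for some $a$. Take $\theta$ small and $r$ dyadic in the stated range. For a suitable $H$ we get $r|h'_{H,a}|\ge c\theta$ on an interval of length $r$. It suffices to take $\delta\le c\theta/3$.
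\end{proof}

\section{Estimates on the generalized neck domain}\label{sec:est}

Throughout this section $u$ is a solution and $E=E(S)$. We denote by $d(z)$ the distance from $z$ to the set of centers. We first treat the part of $S$ where $d$ is large, and then the multiply connected part.

\subsection{Decay on strip necks}

Call a component of a level set of $s$ {\bf thin} if it contains a point with $d\ge m+3$. Near such a segment, $\rho=r_0$ by Lemma \ref{lem:center}, so $u$ has oscillation at most $Cb$ on it. A segment through a tip meets three of the Lagrangians. For small $b$, (L2) therefore shows that a thin segment contains no tip, and that its image is within $Cb$ of a point $x\in L_i\cap L_j$.

The union of the thin segments is thus a union of rectangles $[s_1,s_2]\times[i,j]$, possibly infinite. Those of length at least $10$ are called {\bf necks}. For a neck $N$, let $R_N$ be its length and let $d_N$ be the distance to its finite ends.

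We have $d\le m+3$ on these ends. Hence $d\le m+8$ outside the necks and wherever $d_N\le5$. A cell is called {\bf thick} if it meets $\set{d\le m+10}$.

Choose coordinates at $x$ in which $L_i$ and $L_j$ are linear. By transversality, the operator
\[
D_0=\partial_s+J_y(x)\partial_y:W^{1,4}\to L^4
\]
with these boundary conditions is invertible on $\Real\times[i,j]$ (see \cite{Fl}). It stays invertible with weights $e^{\pm\gamma\abs{s-s_0}}$ for a small $\gamma>0$. By summation, it is also invertible for the supremum of the norms on pieces of unit length.

\begin{lem}\label{lem:strip}
There is a constant $d_1$ such that no marker square, and no square of a term with nonzero amplitude, meets the part $\set{d_N\ge d_1}$ of a neck $N$. On $N$ we have
\begin{equation}\label{eqn:decay}
\abs{u-x}+\abs{du}+\abs{\nabla^2u}\le Ce^{-\gamma d_N}.
\end{equation}
Moreover, $u$ has a center, and $E\ge c$.
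\end{lem}

\begin{proof}
In our coordinates, $\abs{D_0u}\le Cb\abs{du}+C\abs\Theta$ on $N$. Cut off near the ends, apply the weighted estimate and absorb the first term. On the piece of unit length at $s_0$, we obtain
\begin{equation}\label{eqn:weighted}
\norm u_{W^{1,4}}\le Ce^{-\gamma d_N(s_0)}+C\big\Vert e^{-\gamma\abs{s-s_0}}\Theta\big\Vert_{L^4(N)}.
\end{equation}
The last term is at most $\varepsilon'$. Where $d_N$ is large, the oscillation of $u$ is thus too small for a marker. The first claim follows from (A1). Using it in \eqref{eqn:weighted} and \eqref{eqn:elliptic} gives \eqref{eqn:decay}.

If there were no center, $S$ would be a single neck with $d_N=\infty$, and $u$ would be constant. So there is a center, hence a marker, and $E\ge c$ by Lemma \ref{lem:size}.
\end{proof}

\subsection{The total depth of the ghost cells}

Weak exactness enters through the following lemma. It excludes long annular necks, and so forces the generalized neck domain to keep branching.

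\begin{lem}\label{lem:branch}
There is a constant $A$ such that, if $A\rho(z)\le\lambda\le r_0/A$, then some center $w$ satisfies $\lambda\le\dist(z,w)\le A\lambda$.
\end{lem}

\begin{proof}
Suppose that there is none. If $2\lambda\le\dist(z,z')\le A\lambda/2$, then Lemma \ref{lem:center} gives $\rho(z')\ge\dist(z,z')/6$.

For a large absolute constant $A$, we can choose $\lambda'\in[100\lambda,A\lambda/100]$ with the following property. Each of the two distances from $z$ to $\partial S$ and to the set of tips is either at most $\lambda'/100$ or at least $100\lambda'$. Let $D$ be the ball of radius $\lambda'$ about the nearby tip if there is one, otherwise about a nearby boundary point if there is one, and otherwise about $z$. It is a slit disc, a half disc or a disc, and it contains $B(z,5\rho(z))$.

By \eqref{eqn:elliptic}, $\lambda'\abs{du}\le C(b+\varepsilon')$ on $2D\setminus D$. So the curve that separates $D$ from the rest of $S$ has an image of length at most $C(b+\varepsilon')$. This image is a loop, or an arc with both ends on the same $L_i$. Cap it off by a small disc or half disc. Then (L1) gives $\int_Du^*\omega\le C(b+\varepsilon')^2$.

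By \eqref{eqn:energy} and Lemma \ref{lem:size}, $E(D)\le Cb^2+\varepsilon'(1+E(D))$. For small $b$ and $\varepsilon$, this contradicts $E(D)\ge c_0$.
\end{proof}

\begin{prop}\label{prop:depth}
There is $K_0$, depending only on $m$ and $r_0$, with the following property. For each thick cell $B=B(z_B,r_B)$ one can choose a center $w_B$ within $K_0\rho(z_B)$ of $z_B$ so that
\begin{equation}\label{eqn:depth}
\sum_{B\ \mathrm{thick}}\Big(1+\Big|\log\frac{\rho(z_B)}{\rho(w_B)}\Big|\Big)\le CE .
\end{equation}
Moreover, $\min\rho\ge e^{-CE}$, and there are at most $CE$ necks.
\end{prop}

\begin{proof}
For each dyadic $\lambda\le r_0$, choose a maximal $\lambda$-separated subset of $\set{\rho<\lambda}$. For $z$ in this subset, call $(z,\lambda)$ a node. Its {\bf depth} is the least integer $j\ge0$ such that some center $w$ within $10\lambda$ of $z$ has $\rho(w)\ge2^{-j}\lambda$. The depth is finite by Lemma \ref{lem:center}. There are finitely many nodes. Let $n_j$ be the number of those with depth at least $j$.

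We claim that there is a constant $j_0$ such that
\begin{equation}\label{eqn:layer}
n_{j+j_0}\le\tfrac12n_j\qquad\text{for all }j\ge1 .
\end{equation}
Let $(z,\lambda)$ have depth at least $j+j_0$, and put $\lambda'=2^{-j_0}\lambda$. Every center within $10\lambda$ of $z$ has $\rho<2^{1-j}\lambda'\le\lambda'$. One of them, say $w_0$, is within $3\lambda$ of $z$.

Apply Lemma \ref{lem:branch} at $w_0$, at the scales $A\lambda',A^3\lambda',A^5\lambda',\dots$ up to $\lambda/A$. For large $j_0$, this yields at least $cj_0$ centers within $\lambda$ of $w_0$ that are more than $2\lambda'$ apart. They give $cj_0$ distinct nodes $(z',\lambda')$ within $5\lambda$ of $z$, and each of these has depth at least $j$. On the other hand, a given $z'$ is within $5\lambda$ of a bounded number of nodes of scale $\lambda$. This proves \eqref{eqn:layer}.

A node of depth at most $j_0$ has a marker of size comparable to $\lambda$ within $C\lambda$, by Lemma \ref{lem:center}. Each marker is obtained in this way a bounded number of times. Hence $n_0-n_{1+j_0}\le CE$ by Lemma \ref{lem:size}. Together with \eqref{eqn:layer}, this gives $n_0\le CE$, and then $\sum_jn_j\le CE$.

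It remains to pass from nodes to cells. If $\rho(z_B)<r_0/2$, take $\lambda$ with $\rho(z_B)<\lambda\le2\rho(z_B)$ and a node of scale $\lambda$ within $\lambda$ of $z_B$. Let $w_B$ realize its depth. If $\rho(z_B)\ge r_0/2$, take a center $w$ within $m+11$ of $z_B$. When $\rho(w)<r_0$, use a node of scale $r_0$ near $w$ in the same way. When $\rho(w)=r_0$, put $w_B=w$ and charge $B$ to the marker given by Lemma \ref{lem:center}. Each node or marker is used a bounded number of times, and \eqref{eqn:depth} follows.

Finally, there is a node at every dyadic scale in $(\min\rho,r_0]$, and every neck has an end covered by thick cells.
\end{proof}

For each thick cell $B$, let $p_B$ be the marker of $w_B$ from Lemma \ref{lem:center}, and let $\ell_B\in[r_B/20,r_B/10]$ be dyadic. Choose $\theta$ so small that $r_{p_B}\le\ell_B$. Choose $K$ so large that (A2) applies to every square of side $\ell_B$ in the grid of $p_B$ that meets $B$. The resulting terms are called {\bf good}, and they form a set $\mathcal G$. By \eqref{eqn:amp} and \eqref{eqn:depth},
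\begin{equation}\label{eqn:cost}
\sum_{\alpha\in\mathcal G}(1+\abs{\log a_\alpha})\le CE .
\end{equation}

\subsection{Charts of uniform size}\label{sub:chart}

Fix a solution $(\tau^0,u_0)$, with its cells, necks and good terms. Let $\rho_i=\rho(z_i)$, and let $\psi_i$ be a cut-off function in the cell of the tip $z_i$ that equals $1$ near $z_i$. For $\abs{\tau_i-\tau_i^0}<\kappa\rho_i$, the map
\[
\phi_\tau(z)=z+\sum_i(\tau_i-\tau_i^0)\psi_i(z)
\]
identifies $S_{\tau^0}$ with $S_\tau$ and preserves heights.

Write $u\circ\phi_\tau=\exp_{u_0}V$, using a metric for which all $L_i$ are totally geodesic. Give $W=(\tau-\tau^0,V)$ the norm
\[
\norm W=\max_i\abs{\tau_i-\tau_i^0}/\rho_i+\sup_B\norm V_{W^{1,4}(B)} .
\]
For $(0,1)$-forms we use $\sup_B\norm\cdot_{L^4(B)}$. In both spaces the local norms are required to tend to zero at the ends. The {\bf chart} about $(\tau^0,u_0)$ is $U=\set{\norm W<\kappa}$.

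Maps in $U$ satisfy \eqref{eqn:rho}, with a larger constant, for the function $\rho$ of $u_0$. So $r|h'_{H,a}|\ge\delta/4$ forces $\rho\le Cr$ on the corresponding square. For squares with $\rho\le Cr$, the functions $r^jh_{H,a}^{(j)}$, $j\le2$, are smooth on $U$ with bounded differential.

By the implicit function theorem, for small $\kappa$ the markers of $u_0$ continue smoothly over all of $U$, with
\begin{equation}\label{eqn:ds}
\norm{ds_p}\le Cr_p,\qquad\norm{d\Delta_p}\le C .
\end{equation}
The continuations include every marker with $\Delta_p>3/4$ of every map in $U$. Hence, on $U$, \eqref{eqn:main} is a smooth equation in $(t,W,\xi)$, where $\xi$ is indexed by one fixed finite set of terms.

By (A1), $\rho_i\le C(\ell+\abs{\tau_i-s_p})$ for every factor in a nonzero product in \eqref{eqn:amp}. It follows that $\norm{da_\alpha}\le C(r_p/\ell)^3$, and that the good terms have constant amplitudes on $U$. Summing over terms as before, we see that $\phi_\tau^*\Theta$ and its differential in $W$ are at most $\varepsilon'$ on every cell. In particular, solutions in $U$ satisfy \eqref{eqn:elliptic} and Lemma \ref{lem:strip} with respect to the cells and necks of $u_0$.

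Now fix $t>0$ and the $\xi_\alpha$ with $\alpha\notin\mathcal G$. For $\alpha\in\mathcal G$, use $\eta_\alpha=ta_\alpha\xi_\alpha$ as a variable, and put $\norm\eta=\max\abs{\eta_\alpha}$. After the usual trivialization of the bundle of $(0,1)$-forms, \eqref{eqn:main} becomes an equation $\Psi(W,\eta)=0$.

\begin{prop}\label{prop:inverse}
For suitable $\mathcal E$, $\kappa$ and $\varepsilon$, there is a linear operator $\mathcal D$ with a right inverse $\mathcal R$, both of norm at most $C$, such that
\[
\norm{d\Psi-\mathcal D}\le\frac1{2\norm{\mathcal R}}\qquad\text{on }U\times\set{\norm\eta\le\varepsilon}.
\]
\end{prop}

\begin{proof}
Let $D$ be the linearization of $(du)^{0,1}_J$ at $W=0$, and put
\[
\mathcal D(W,\eta)=DW-\sum_{\alpha\in\mathcal G}(\Pi_{u_0}e_Q[\eta_\alpha])^{0,1}.
\]
This operator is bounded, since the good squares of a cell $B$ lie in $2B$. The usual quadratic estimate on each cell and the bounds above give $\norm{d\Psi-\mathcal D}\le C\kappa+\varepsilon'$. So we only have to construct $\mathcal R$. We keep $\tau=\tau^0$.

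On a neck, $D$ is within $C(b+\varepsilon')$ of $D_0$, so it has a bounded right inverse there. On a disc or half disc of small fixed radius in a cell, $D$ is a small perturbation of $\bar\partial$ with real boundary conditions, after a change of frame. The Cauchy transform, with reflection at the boundary, gives a bounded right inverse there too.

Cover $S$ with bounded overlap by the necks and by such small sets contained in $\set{d\le m+10}$. Call the local inverses $\mathcal R_\nu$. Take a partition of unity $\chi_\nu$, and cut-off functions $\tilde\chi_\nu$ equal to $1$ on the support of $\chi_\nu$. On a neck, we let them vary only where $d_N\le5$. For $\mathcal R_0f=\sum\tilde\chi_\nu\mathcal R_\nu(\chi_\nu f)$, we get
\[
D\mathcal R_0f=f+g,\qquad g=\sum_\nu\big(d\tilde\chi_\nu\otimes\mathcal R_\nu(\chi_\nu f)\big)^{0,1}.
\]
The error has gained a derivative. It is a sum of forms $g_B$ supported in the thick cells, with $\norm{g_B}_{W^{1,4}}\le C\norm f$.

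Consider the good squares of $B$. Cut $g_B$ off in a thin neighborhood of their edges. Since $g_B$ is bounded, this changes it in $L^4(2B)$ by as small a multiple of $\norm f$ as we like. Transport what remains in each square to $(0,1)^2$. It has a fixed compact support and is bounded in $W^{1,4}$ by $C\norm f$. Note that the tips lie on edges and have been removed.

By Rellich's theorem, a fixed linear operator of finite rank with values in $C_c^\infty$ approximates these forms in $L^4$ as well as we like. Let $\mathcal E$ contain its range. We obtain a bounded linear map $f\mapsto\eta(f)$ with
\[
\norm{\mathcal D(\mathcal R_0f,\eta(f))-f}\le\tfrac12\norm f .
\]
A Neumann series gives $\mathcal R$.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

There are three steps. We define the averaged counts and compare them with $\mu$. Then we bound the contribution of one chart. Finally we sum over the charts.

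\subsection{The averaged structure}

Fix $\mathbf x$ and $\beta$, and let $\iota$ denote the expected dimension of the space of polygons modulo translation. We treat each value of $\iota$ separately.

A {\bf broken solution} is a tree of solutions, each taken modulo translation, with matching corners and a common value of $t$. Let $\mathcal K$ be the space of all broken and unbroken solutions of total class $\beta$, with $t$ and $\xi$ forgotten. It is compact in the usual Gromov--Floer topology. Indeed, Proposition \ref{prop:depth} bounds the number of thick cells and bounds $\rho$ from below, so \eqref{eqn:elliptic} and \eqref{eqn:decay} apply. Each piece of a limit has a center and is thus nonconstant.

When a neck is long, every factor in \eqref{eqn:amp} that relates a marker on one side to a tip on the other side is $0$ or $1$. The terms with nonzero amplitude are then exactly those of the two sides, regarded as separate polygons. So the perturbation splits, and {\it different pieces use disjoint sets of variables} $\xi_\alpha$.

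Over a small open set $\mathcal U\subset\mathcal K$, the terms are indexed by a fixed finite set, as in Section \ref{sub:chart}. Let $\overline{\mathcal M}_{\mathcal U}$ be the set of triples $(t,\xi,\mathbf u)$ that solve \eqref{eqn:main}, with $\mathbf u\in\mathcal U$ and all $\abs{\xi_\alpha}<\varepsilon$. On each piece, the linearization in $(\tau,u,\xi)$ is onto. For $t>0$ this is Proposition \ref{prop:inverse}, and for $t=0$ it is the regularity of $J$. In the appendix we deduce the following lemma.

\begin{lem}\label{lem:glue}
$\overline{\mathcal M}_{\mathcal U}$ is a $C^1$ manifold with corners. Apart from $t=0,1$, its faces are the fiber products over $t$ of the spaces for two pieces, and the inverse neck lengths are boundary defining functions. The function $t$ is a submersion on each breaking stratum. The variables $\xi$, the relative positions of markers and tips in a piece, and the restrictions of $u$ to compact parts of a piece are $C^1$.
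\end{lem}

Choose a top degree form of integral one with compact support in the open $\varepsilon$-ball of $\mathcal E$. Let $\mathsf P$ be the product of its pullbacks by all the $\xi_\alpha$. This is a closed form on $\overline{\mathcal M}_{\mathcal U}$.

Choose a finite partition of unity $\chi_{\mathcal U}$ on $\mathcal K$ that is $C^1$ on these manifolds. One can build it from bump functions of the inverse neck lengths, the positions of tips, and the squared $L^2$ distances between truncated pieces. Integration along the fibers of $t$ gives a continuous form
\[
\sum_{\mathcal U}t_*(\chi_{\mathcal U}\mathsf P)
\]
of degree $-\iota$ on $[0,1]$. We write it as $n_t(\mathbf x,\beta)$ if $\iota=0$, and as $c_t(\mathbf x,\beta)\,dt$ if $\iota=-1$. In all other cases it vanishes.

The orientations used here are the usual ones \cite[Sections 11--12]{S}. This makes sense because the perturbation changes the linearization by a compact operator, and $\mathcal E$ has even dimension.

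On an overlap, two index sets differ locally by a relabeling and by terms whose amplitude is identically zero. Such a term multiplies the manifold by a ball, over which its factor of $\mathsf P$ integrates to one. So all these integrals are independent of the index set.

Apply Stokes' theorem to $f(t)\chi_{\mathcal U}\mathsf P$ for $\iota=0$ and $f\in C_c^\infty(0,1)$, and sum over $\mathcal U$. The terms with $d\chi_{\mathcal U}$ cancel by the preceding paragraph. On a face, $\mathsf P$ is the product of the forms of the two pieces, so its fiber integral is the product of theirs. The expected dimensions of the pieces add up to $-1$. Hence only the pairs $(0,-1)$ and $(-1,0)$ contribute.

The faces are oriented by the same gluing isomorphisms of determinant lines as in the ordinary $A_\infty$ relation, so we obtain the pseudo-isotopy equation of \cite{F2}. To state it, let $\mu_t$ and $c_t$ be the coderivations of the bar coalgebra with coefficients $n_t$ and $c_t$. With the overall sign of $c_t$ chosen suitably,
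\[
\frac{d\mu_t}{dt}=c_t\mu_t-\mu_tc_t .
\]
At $t=0$ the equation does not involve $\xi$, so $\mu_0=\mu$.

Every class that occurs satisfies $1+\abs\beta\le C\omega(\beta)$, by \eqref{eqn:energy} and Lemma \ref{lem:strip}. Therefore Picard iteration for $d\Phi_t/dt=c_t\Phi_t$, $\Phi_0=\mathrm{id}$, terminates below each level of area. The solution $\Phi_t$ is a coalgebra automorphism, because $c_t$ is an even coderivation. Both $\mu_t\Phi_t$ and $\Phi_t\mu$ solve the same linear initial value problem, so they are equal.

Thus $\tilde\mu:=\mu_1$ is an $A_\infty$ structure, and $\Phi_1$ is the isomorphism required in part (1) of Theorem \ref{thm:main}. We put $\tilde n=n_1$.

\subsection{The contribution of one chart}

From now on, $t=1$ and $\iota=0$. Take the form on $\mathcal E$ to be nonnegative. Integration of the density $\abs{\mathsf P}$ then defines a measure $\mathsf m$ on the set of unbroken solutions modulo translation. It is again independent of the index sets. We have to bound the total mass of the solutions with $\omega(\beta)\le E$, and we may assume $E\ge c$.

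\begin{lem}\label{lem:local}
Let $U$ be the chart about such a solution $u_0$. The solutions that have a translate in $\set{\norm W<\kappa/2}$ have total mass at most
\[
e^{CE}\prod_Ne^{-\gamma R_N/2},
\]
where $N$ runs over the finite necks of $u_0$.
\end{lem}

\begin{proof}
There are at most $CE$ necks, so we may ignore those shorter than a large constant. Cutting the remaining finite necks in the middle divides $S$ into pieces, and each piece contains a marker. Let $p_0$ be a marker in the piece that contains the output.

{\bf Step 1.} We reduce to a volume estimate. By \eqref{eqn:elliptic}, a solution with $\norm W<\kappa/2$ stays in $U$ under translations of size at most $c\min\rho$. Translation increases $s_{p_0}$ at unit speed. Since $\min\rho\ge e^{-CE}$, the mass in question is at most $e^{CE}\int\abs{\mathsf P\wedge ds_{p_0}}$, where the integral is over all solutions $(W,\xi)$ with $W\in U$.

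Use Fubini's theorem to fix the $\xi_\alpha$ with $\alpha\notin\mathcal G$, and substitute $\eta_\alpha=a_\alpha\xi_\alpha$ for the others. By \eqref{eqn:cost}, the density of $\mathsf P$ in the variables $\eta$ is at most $e^{CE}$. It is therefore enough to bound $\int_M\abs\Omega$, where
\[
M=\set{(W,\eta):W\in U,\ \norm\eta<\varepsilon,\ \Psi(W,\eta)=0},\qquad\Omega=d\eta\wedge ds_{p_0}.
\]
Here $d\eta$ is the volume form of $\mathcal E^{\mathcal G}$. The manifold $M$ has dimension $n=\abs{\mathcal G}\dim\mathcal E+1\le CE$.

{\bf Step 2.} We reduce to one tangent space. For $v,v'\in M$, Proposition \ref{prop:inverse} gives $\norm{\mathcal R\mathcal D(v-v')}\le\frac12\norm{v-v'}$. So $\mathrm{id}-\mathcal R\mathcal D$ embeds $M$ into a ball of bounded radius in the $n$-dimensional space $\ker\mathcal D$, and its inverse is $2$-Lipschitz. Hence
\[
\int_M\abs\Omega\le C^n\sup_{v\in M}\abs\Omega(\mathbb B_v).
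\]
Here $\mathbb B_v$ is the unit ball of $T_vM$, and $\abs\Omega(\mathbb B_v)$ is its volume for the constant density $\abs{\Omega_v}$.

{\bf Step 3.} We use the necks. Fix $v\in M$. Stretch a neck $N$ in a piece of unit length at its middle, translating everything beyond it, tips included. Let $W_N$ be the derivative of this deformation. Then $ds_p(W_N)=1$ for the markers beyond $N$, and $ds_p(W_N)=0$ for the others.

The perturbation moves along with the map. So $d\Psi(W_N,0)$ is supported in the stretched piece, and its norm is at most $Ce^{-\gamma R_N/2}$ by \eqref{eqn:decay}. These supports are disjoint for different necks.

Let $A_1$ be a large constant, and consider all tuples $\sigma$ with
\[
\sigma_N\in A_1\mathbb Z\cap[0,e^{\gamma R_N/2}].
\]
Since $d\Psi$ has a right inverse of norm at most $C$, there are $Z_\sigma\in T_vM$ within distance $C$ of $(\sum\sigma_NW_N,0)$. This $C$ does not depend on $A_1$.

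If $\sigma\ne\sigma'$, choose a neck where they differ such that they agree on all necks between it and the output. For a marker $p$ in the next piece, $\abs{ds_p(Z_\sigma-Z_{\sigma'})}\ge A_1-C$. By \eqref{eqn:ds}, the balls $Z_\sigma+\mathbb B_v$ are disjoint if $A_1$ is large.

On all of these balls, the $\eta$-components and $ds_{p_0}$ are bounded by $C$. So their union has $\abs\Omega$-volume at most $C^n$. There are at least $\prod_N(e^{\gamma R_N/2}/A_1)$ of them, and the lemma follows.
\end{proof}

\subsection{Summing over the charts}

Translate each solution so that its outgoing neck ends at $s=0$. Fix a small $\kappa'>0$, and then $d_2$ so large that the right hand side of \eqref{eqn:decay} is below $\kappa'$ for $d_N\ge d_2$. The {\bf core} is obtained from $S$ by removing the parts $\set{d_N>d_2}$ of the necks. To a solution with given $\mathbf x$ and with $\omega(\beta)\le E$, we assign the following data.

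(D1) The set of unit squares of the standard grid that meet the core. There are at most $CE$ of them, and in each row the first is at the same fixed position.

(D2) Their subdivision into maximal dyadic squares $Q$ of side at most $\frac12\inf_Q\rho$. These sides are comparable to $\rho$, so there are at most $CE$ such squares by Proposition \ref{prop:depth}.

(D3) Each $\tau_i$, up to $\kappa'$ times the side of an adjacent square.

(D4) The values of $u$, up to $\kappa'$, on a net of bounded cardinality in each square of (D2). By \eqref{eqn:rho}, the net can be chosen so that these values determine $u$ on the square up to $3\kappa'$.

Given (D1), the remaining data take at most $e^{CE}$ values, since (D2) is an ordered forest with at most $CE$ vertices.

Suppose that $(\tau^0,u_0)$ and $(\tau,u)$ have the same data. Their functions $\rho$ are then comparable, and $\abs{\tau_i-\tau_i^0}\le C\kappa'\rho_i$. The maps are uniformly close on the squares of (D1). On the rest of each row, both are close to the same intersection points. Also, $u_0$ and $u\circ\phi_\tau$ are bounded in $C^2$ on every cell. By interpolation, $(\tau,u)$ satisfies $\norm W<\kappa/2$ in the chart about $(\tau^0,u_0)$, provided that $\kappa'$ is small. So one application of Lemma \ref{lem:local} covers all solutions with given data.

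Let $g$ be the number of unit squares omitted in (D1) between the first and the last square of a row, summed over the rows. Each omitted square lies in a finite neck, so $g\le m\sum_NR_N$. Now (D1) is determined by the number of squares in each row and by at most $CE$ gap lengths. Summing a geometric series for each gap, we get
\[
\sum_{\text{(D1)}}e^{-\gamma g/(2m)}\le e^{CE}.
\]
Hence the total mass of $\mathsf m$ on $\set{\omega(\beta)\le E}$ is at most $e^{CE}$. This mass dominates $\sum\abs{\tilde n(\mathbf x,\beta)}$, and Theorem \ref{thm:main} is proved.

\section{An application}\label{sec:app}

We now prove Theorem \ref{thm:app}. The category is recovered from a directed one by localization. This device is due to Abouzaid and Seidel; see \cite[Section 3]{GPS}.

\subsection{An infinite directed category}

First, $F$ is an algebraically closed field. Indeed, if $f\in F$ has positive valuation, its norm $\sum\abs{a_i}T^{\lambda_i}$ tends to $0$ as $T\to0$. So geometric series, and the iteration that proves Hensel's lemma, converge in $F$. Thus $F$ is a henselian valued field with residue field $\mathbb C$ and divisible value group. Such a field is algebraically closed. The same holds for $\Lambda$.

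Let $\mathcal F$ be a strictly unital minimal model of the category in the theorem, and extend $Y_a$ periodically to all integers $a\ge0$. Let $\mathcal O$ be the directed category with objects $0,1,2,\dots$. Its morphism spaces are $\hom(a,a')=\mathcal F(Y_a,Y_{a'})$ for $a<a'$, the multiples of the unit for $a=a'$, and zero otherwise. Let $\mathcal O_m$ be its part on the objects $0,\dots,m$.

Generic Hamiltonian perturbations $L_a$ of $Y_a$, for $a\le m$, satisfy (L1) and (L2). They are quasi-isomorphic to the $Y_a$, so their directed category is quasi-isomorphic to $\mathcal O_m$ (see \cite{Au,S}). Apply Theorem \ref{thm:main}, substitute $T^\beta\mapsto T^{\omega(\beta)}$, and take a minimal model over $F$. We obtain a minimal directed category $\mathcal B_m$ over $F$ with $\mathcal B_m\otimes\Lambda\cong\mathcal O_m$.

An isomorphism between two such categories consists of finitely many tensors subject to algebraic conditions. By the Nullstellensatz, the restriction of $\mathcal B_{m+1}$ is therefore isomorphic to $\mathcal B_m$ over $F$. Extend this isomorphism by the identity on the new morphism spaces, and transport the structure. Inductively, we may assume that $\mathcal B_{m+1}$ restricts to $\mathcal B_m$. Let $\mathcal B$ be the union.

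The isomorphisms $\mathcal B_m\otimes\Lambda\to\mathcal O_m$ form a nonempty torsor under the algebraic group $\operatorname{Aut}(\mathcal O_m)$. Those that extend to level $m'$ form a coset of a closed subgroup. A descending chain of closed subgroups stabilizes, so this inverse system satisfies the Mittag-Leffler condition. Its limit is nonempty, and hence $\mathcal B\otimes\Lambda\cong\mathcal O$.

\subsection{Localization}

The even elements of $\hom(a,a+n)$ that are invertible in $\mathcal F$ form a nonempty Zariski open set. So we can choose such elements $f_a$ in $\mathcal B$. Let $\mathcal B[f^{-1}]$ be the localization, that is, the $A_\infty$ quotient by the cones of the $f_a$. Its morphism complexes are bar complexes, so it commutes with extension of scalars.

For fixed $a'$, composition with the morphisms $f_{a'+jn}$ gives
\[
\varinjlim_jH^*\mathcal O(a,a'+jn)\cong\mathcal F(Y_a,Y_{a'}).
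\]
As a functor of $a$, this turns every $f_a$ into an isomorphism. It therefore vanishes on their cones. Filter the bar complex by length. In the direct limit, all graded pieces except the first are acyclic. Hence the same limit computes $H^*\mathcal O[f^{-1}](a,a')$.

It follows that the tautological functor $\mathcal O\to\mathcal F$ induces a quasi-equivalence $\mathcal O[f^{-1}]\to\mathcal F[f^{-1}]$. The target is quasi-equivalent to $\mathcal F$, since the $f_a$ are already invertible there. A minimal model over $F$ of the part of $\mathcal B[f^{-1}]$ on the objects $0,\dots,n-1$ is the model required in Theorem \ref{thm:app}.

\appendix
\section{Gluing along a strip neck}

We prove Lemma \ref{lem:glue}. The perturbation vanishes deep inside the necks, so only the ordinary equation has to be studied there.

Let $\mathcal H$ be the space of traces on a vertical segment of $W^{1,4}$ maps with the linear boundary conditions of $D_0$. Let $\mathcal H^+$ and $\mathcal H^-$ be the traces of the kernel of $D_0$ on the right and on the left half strip. Then $\mathcal H=\mathcal H^+\oplus\mathcal H^-$. Indeed, given $w$, put $w'=D_0^{-1}(1_{s>0}D_0w)$. The trace of $w-w'$ lies in $\mathcal H^+$ and that of $w'$ lies in $\mathcal H^-$. The sum is direct because $D_0$ is injective. Let $\pi^\pm$ be the projections.

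On $[0,R]\times[i,j]$ with $R$ large, the map
\[
w\mapsto(D_0w,\pi^+w(0),\pi^-w(R))
\]
has a uniformly bounded inverse. It is injective, because an element of its kernel extends to an element of $\ker D_0$ on the whole strip. An inverse up to an error $O(e^{-cR})$ is obtained from $D_0^{-1}$ by adding kernel elements of the two half strips.

By the inverse function theorem, small $J$-holomorphic maps on this rectangle are parametrized by $h=(\pi^+w(0),\pi^-w(R))$ in a fixed ball. Write
\[
G_R(h)=(\pi^-w(0),\pi^+w(R))
\]
for the remaining boundary values. Define $G_\infty$ in the same way from the two half strips.

Changing $R$ amounts to stretching a piece of unit length. So $G_R(h)$ is uniformly bounded in $C^2$ as a function of $(h,R)$. The sum of the two half strip solutions solves the problem on the rectangle up to $O(e^{-cR})$. Hence $G_R-G_\infty=O(e^{-cR})$. By interpolation, the first derivatives of this difference also decay exponentially, on a smaller ball. Thus $G$ is $C^1$ in $(h,1/R)$ up to $1/R=0$.

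Now take a broken solution. Fix the translation of each piece by prescribing the position of one marker. Truncate each end at which two pieces meet, so far out that the map is small and no term contributes there. A nearby solution, broken or not, is the same as a solution of \eqref{eqn:main} on the truncated pieces whose traces lie on the graphs of the maps $G_{R_N}$, with $R_N\le\infty$. Here we use that a $J$-holomorphic map close to $x$ on a long rectangle is small in $W^{1,4}$, by the proof of \eqref{eqn:weighted}.

This is a $C^1$ equation on a fixed Banach manifold, with parameters $t$ and $1/R_N$. When all $R_N=\infty$, it describes broken solutions, and its linearization in $(\tau,u,\xi)$ is onto. To see this, first correct the boundary values by any section on the truncated pieces. Then extend the remaining error by zero and solve for it on the complete pieces.

The implicit function theorem now gives a $C^1$ manifold with corners on which $t$ and the $1/R_N$ are part of a coordinate system. Other choices of markers and truncations change each $R_N$ by a $C^1$ function, and translate the smooth pieces by $C^1$ amounts. So they give the same $C^1$ structure. This proves the lemma.

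\begin{thebibliography}{FHS}

\bibitem[Au]{Au} D. Auroux, A beginner's introduction to Fukaya categories, in \emph{Contact and symplectic topology}, Bolyai Soc. Math. Stud. 26, 2014.

\bibitem[Ek]{Ek} T. Ekholm, Morse flow trees and Legendrian contact homology in 1-jet spaces, \emph{Geom. Topol.} 11 (2007).

\bibitem[Fl]{Fl} A. Floer, The unregularized gradient flow of the symplectic action, \emph{Comm. Pure Appl. Math.} 41 (1988).

\bibitem[FHS]{FHS} A. Floer, H. Hofer and D. Salamon, Transversality in elliptic Morse theory for the symplectic action, \emph{Duke Math. J.} 80 (1995).

\bibitem[F1]{F1} K. Fukaya, Mirror symmetry of abelian varieties and multi-theta functions, \emph{J. Algebraic Geom.} 11 (2002).

\bibitem[F2]{F2} K. Fukaya, Cyclic symmetry and adic convergence in Lagrangian Floer theory, \emph{Kyoto J. Math.} 50 (2010).

\bibitem[GPS]{GPS} S. Ganatra, J. Pardon and V. Shende, Covariantly functorial wrapped Floer theory on Liouville sectors, \emph{Publ. Math. IH\'ES} 131 (2020).

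\bibitem[G]{G} Y. Groman, A thick-thin decomposition of $J$-holomorphic curves, arXiv:1311.7564.

\bibitem[GS]{GS} Y. Groman and J. Solomon, A reverse isoperimetric inequality for $J$-holomorphic curves, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem[I]{I} H. Iritani, Convergence of Gromov--Witten potentials by localization, arXiv:2611.41362.

\bibitem[K]{K} M. Kontsevich, Homological algebra of mirror symmetry, in \emph{Proceedings of the ICM (Z\"urich, 1994)}, Birkh\"auser, 1995.

\bibitem[KS]{KS} M. Kontsevich and Y. Soibelman, Homological mirror symmetry and torus fibrations, in \emph{Symplectic geometry and mirror symmetry}, World Scientific, 2001.

\bibitem[KM]{KM} P. Kronheimer and T. Mrowka, \emph{Monopoles and three-manifolds}, Cambridge University Press, 2007.

\bibitem[MS]{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., AMS, 2012.

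\bibitem[Mc]{Mc} M. McLean, Bounds for genus zero Gromov--Witten invariants, arXiv:2606.16997.

\bibitem[PZ]{PZ} A. Polishchuk and E. Zaslow, Categorical mirror symmetry: the elliptic curve, \emph{Adv. Theor. Math. Phys.} 2 (1998).

\bibitem[RS]{RS} J. Robbin and D. Salamon, Asymptotic behaviour of holomorphic strips, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 18 (2001).

\bibitem[S]{S} P. Seidel, \emph{Fukaya categories and Picard--Lefschetz theory}, EMS, 2008.

\bibitem[Y]{Y} H. Yin, Generalized neck analysis of harmonic maps from surfaces, arXiv:2006.11961.

\bibitem[Z]{Z} A. Zinger, Some conjectures on the asymptotic behavior of Gromov--Witten invariants, arXiv:1610.02971.

\end{thebibliography}
\end{document}
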